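\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[text={6.3in,8.5in},centering,letterpaper]{geometry}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathcal A}
\newcommand{\cs}{\mathbin{\#}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[The concordance genus of sums of torus knots]{The concordance genus of connected sums of torus knots and algebraic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the concordance genus of every linear combination of torus knots, and more generally of algebraic knots. Once summands that cancel have been deleted, it equals the Seifert genus, both smoothly and topologically. In fact, the Alexander polynomial of such a combination divides that of every concordant knot. The proof uses equivariant signatures of finite Heisenberg covers of the fiber surface. Together with the $\tau$--invariant, the result proves Allen's conjecture on which combinations of torus knots are concordant to $L$--space knots.
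\end{abstract}

\maketitle

\section{Introduction}

The {\it concordance genus} $g_c(K)$ is the least Seifert genus of a knot concordant to $K$. It satisfies $g_4\le g_c\le g_3$. For a sum of positive torus knots the three numbers agree in the smooth category, by the work of Kronheimer and Mrowka~\cite{km}. When mirror images are allowed, the four-genus can be much smaller than the Seifert genus. Livingston and Van Cott~\cite{lv} computed it for several families $aT(p,q)\cs -bT(p',q')$ by playing the Tristram-Levine signature function against the Upsilon invariant.

Whether any of this cancellation can be achieved by a concordance is a different problem, not treated in~\cite{lv}. The standard lower bound on $g_c$ comes from the jumps of the signature function, which force factors in the Alexander polynomial of every concordant knot. Kearney~\cite{kearney} obtained a formula for certain sums of $(2,n)$--torus knots, but the signature bound loses information whenever jumps cancel. For $K=T(2,105)\cs -T(2,15)$ it gives only $g_c(K)\ge 45=g_4(K)$, while $g_3(K)=59$. Casson-Gordon invariants can improve such bounds~\cite{liv-gc}. They are built on the homology of prime power branched covers, however, and the factor $\Phi_{30}^2$ of $\Delta_K$ contributes nothing to that homology.

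A related problem asks which combinations of torus knots are concordant to $L$--space knots. Following examples of Zemke~\cite{zemke}, Livingston~\cite{liv-L} excluded all nontrivial sums of positive torus knots. Allen~\cite{allen} treated combinations of two torus knots and conjectured that only the positive torus knots themselves occur. Guyer and Sachen~\cite{gs} proved her conjecture for combinations of $(2,n)$--torus knots.

We settle both problems. Algebraic knots are understood to be nontrivial; they include the positive torus knots. Concordances and slice disks are locally flat unless they are called smooth. We write $\A(K)$ for the rational Alexander module.

\begin{theorem}\label{main}
Let $K=a_1K_1\cs\cdots\cs a_rK_r$, where the $K_i$ are distinct algebraic knots and $a_i\in\Z$. If $J$ is concordant to $K$, then $\A(K)$ is a quotient of a submodule of $\A(J)$, and $\Delta_K$ divides $\Delta_J$. Consequently, in both the smooth and the topological category,
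$$g_c(K)=\sum_i |a_i|\,g_3(K_i).$$
\end{theorem}

\begin{theorem}\label{lspace}
Let $K$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item $K$ is smoothly concordant to a strongly quasipositive knot if and only if $a_i\ge0$ for all $i$.
\item {\rm (Allen's conjecture.)} If the $K_i$ are torus knots and $K$ is smoothly concordant to an $L$--space knot, then $K$ is the unknot or a single positive torus knot.
\end{enumerate}
\end{theorem}

Theorem~\ref{main} is deduced by applying the next result to $K\cs -K$.

\begin{theorem}\label{disks}
Let $W$ be the exterior of a slice disk for $K_1\cs\cdots\cs K_r$, where each $K_i$ is an algebraic knot or the mirror image of one. Then the indices can be partitioned into pairs $\{i,j\}$ with $K_j=-K_i$, in such a way that the kernel of
$$\A(K_1)\oplus\cdots\oplus\A(K_r)\to H_1(\widetilde W;\Q)$$
is the direct sum, over the pairs, of graphs of isomorphisms $\A(K_i)\to\A(K_j)$.
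\end{theorem}

We write a signature of a linear combination as an explicit sum of elementary terms, and find a place where the terms can be told apart. For Theorem~\ref{lspace} we follow~\cite{lv} in pairing the resulting bound with a Heegaard Floer bound that sees something different; here that is $\tau$, which up to sign is the initial slope of Upsilon. The new step is to replace the Tristram-Levine signature by that of a Heisenberg cover. This attaches an integer label to each summand, and terms with different labels cannot cancel.

The remaining tools have a long history. Covers of prime power order were introduced into concordance by Casson and Gordon~\cite{cg1}, and towers of them were studied by Cha~\cite{cha}. Milnor duality was applied to covers of fiber surfaces in~\cite{cg2}. The cancellation in pairs of fixed point data is familiar from the cobordism theory of surface diffeomorphisms~\cite{bonahon,ee}. Doubling a concordance to constrain a whole concordance class is used in Floer and Khovanov homology; see~\cite{lobb}. Sums of iterated torus knots were examined in~\cite{ckp,hkl,miyazaki}, where the question is whether a given sum is slice or ribbon. We need Theorem~\ref{disks} for sums that are obviously slice, in order to control every disk that they bound.

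\subsection{The stable concordance genus}
Kearney~\cite{kearney} introduced the semi-norm $\lim_{n\to\infty} g_c(nK)/n$. By Theorem~\ref{main}, it takes the value $\sum|a_i|g_3(K_i)$ on $\sum a_iK_i$. On the span of finitely many torus knots its unit ball is therefore a cross-polytope. This contrasts with the stable four-genus, whose dependence on the coefficients is much more intricate~\cite{lv}.

\subsection{Outline}
Section~\ref{review} collects the facts we need about signatures and infinite cyclic covers, and Section~\ref{monodromy} describes the monodromy of a sum of algebraic knots. Section~\ref{identity} proves the signature identity on which everything rests. Sections~\ref{sec-disks}, \ref{sec-main} and~\ref{sec-lspace} contain the proofs of Theorems~\ref{disks}, \ref{main} and~\ref{lspace}. Section~\ref{limits} describes the limits of the method.

\section{Review of signatures and cyclic covers}\label{review}

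Surfaces are oriented and may be disconnected. A subspace of the first homology of a closed surface is {\it Lagrangian} if it equals its orthogonal complement for the intersection form $x\cdot x'$. Set
$$\kappa(\zeta)=\frac{1+\zeta}{1-\zeta}=1+2\zeta+2\zeta^2+\cdots,\qquad\text{so that}\qquad \kappa(\zeta^{-1})=-\kappa(\zeta).$$

\begin{lemma}\label{gsig}
Let $\gamma$ be an orientation preserving diffeomorphism of finite order of a closed surface $Y$. Suppose that it has isolated fixed points, with rotation eigenvalues $\zeta_1,\dots,\zeta_n$. If $\gamma$ preserves a Lagrangian in $H_1(Y;\Q)$, then $\sum\kappa(\zeta_i)=0$.
\end{lemma}

\begin{proof}
Choose an invariant complex structure. The $G$--signature theorem for surfaces~\cite{ab} says that $\sum\kappa(\zeta_i)$ is, up to sign, the difference of the traces of $\gamma$ on $H^{1,0}$ and $H^{0,1}$. The Hermitian intersection form is definite on each of these spaces. Hence the complexification of the Poincar\'e dual of the Lagrangian projects isomorphically to both, and the traces agree.
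\end{proof}

Milnor~\cite{milnor} showed that an infinite cyclic cover of a compact oriented $4$--manifold satisfies $3$--dimensional Poincar\'e duality over $\Q$, provided its rational homology is finite dimensional. The usual argument for the boundary of a $3$--manifold then gives the following; compare~\cite{cg2}.

\begin{lemma}\label{milnor}
Let $\widehat X$ be a connected infinite cyclic cover of a compact oriented $4$--manifold $X$, with $H_*(\widehat X;\Q)$ finite dimensional. Suppose that the covering is induced on $\partial X$ by a fibration over the circle with fiber $Y$, so that $\partial\widehat X=Y\times\R$. Then the kernel of $H_1(Y;\Q)\to H_1(\widehat X;\Q)$ is Lagrangian.
\end{lemma}

Call a compact oriented topological $4$--manifold $W$ a {\it filling} for a knot if $\partial W$ is the zero surgery on the knot and the meridian induces an isomorphism $H_*(S^1)\to H_*(W)$. Locally flat surfaces have normal bundles~\cite{fq}, so the exterior of a slice disk is a filling. The exterior of a concordance from $K$ to $J$ is a filling for $K\cs -J$. We will prove Theorem~\ref{disks} for all fillings.

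Write $\widetilde W$ for the infinite cyclic cover, $t$ for its deck transformation, and $W_R$ for the $R$--fold cyclic cover. Recall that $W$ has the homotopy type of a finite complex.

\begin{lemma}\label{circle}
Let $W$ be a filling and $\ell$ a prime.
\begin{enumerate}
\item $H_1(\widetilde W;\Z)\otimes\Z[1/\delta]$ is finitely generated over $\Z[1/\delta]$ for some integer $\delta>0$.
\item $H_*(\widetilde W;\Q)$ and $H_*(\widetilde W;\F_\ell)$ are finite dimensional.
\item If $R$ is a power of $\ell$, then $H^2(W_R;\F_\ell)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Wang sequence, $t-1$ is bijective on $H_k(\widetilde W)$ for $k>0$, with any of these coefficients. These modules are finitely generated, so each is annihilated by a polynomial $f$ with $f(1)=1$. This gives (2). Inverting the two extreme coefficients of $f$ gives (1). Modulo $\ell$ we have $t^R-1=(t-1)^R$, so (3) follows from the Wang sequence of $W_R$.
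\end{proof}

\section{The monodromy of a sum of algebraic knots}\label{monodromy}

An algebraic knot is an iterated cable $T(p_1,q_1;\dots;p_k,q_k)$ in which the $p_j$ are the winding numbers, $p_j,q_j\ge2$ are coprime, and $q_{j+1}>p_jq_jp_{j+1}$~\cite{en}. In Sections~\ref{monodromy}--\ref{sec-disks} we fix $K=K_1\cs\cdots\cs K_r$ with $r\ge1$. Each summand is either an algebraic knot, in which case we give it the sign $\varepsilon=1$, or the mirror image of one, with $\varepsilon=-1$. Repetitions are allowed.

\begin{definition}
A {\it level} $e$ consists of a summand together with one of its cabling stages $j\in\{1,\dots,k\}$. It is a {\it top level} if $j=k$. Put
$$w_e=p_{j+1}\cdots p_k,\qquad n_e=\varepsilon p_jq_j,\qquad \alpha_e=\exp(2\pi\sqrt{-1}/n_e).$$
Put $\beta_e=1$ at a top level, and $\beta_e=\exp(2\pi\sqrt{-1}\,\varepsilon p_{j+1}/q_{j+1})$ otherwise. Let $N$ be a common multiple of all the numbers $w_e|n_e|$.
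\end{definition}

The top levels are those with $w_e=1$. Always $\alpha_e\ne\beta_e$, since their orders differ. Within one summand, $w_e$ strictly decreases with $j$ and $w_e|n_e|$ strictly increases.

The zero surgery on $K$ is the mapping torus of a diffeomorphism $h$ of a closed surface $\Sigma$. The following description is standard~\cite{en}.

\begin{itemize}
\item For each level $e$ there is a subsurface $F_e$ with $w_e$ components, which $h$ permutes cyclically. Each component is a fiber surface of the $j$th stage knot and has one boundary circle. The subsurfaces belonging to one summand are nested, and increase with $j$.
\item An annulus {\it of level $e$} is attached to the outside of each boundary circle of $F_e$. The outer ends of the top level annuli together bound a connected planar surface $P$, on which $h$ is the identity.
\item The map $h^N$ is the identity outside the annuli.
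\item The map $h^{w_e}$ preserves each annulus of level $e$. If both ends are oriented parallel to $\partial F_e$, it rotates the inner end by $\alpha_e$ and the outer end by $\beta_e$.
\end{itemize}

To see the rotation numbers, recall that $h$ is the return map along the Seifert fibers of the torus knot exteriors and cable spaces. Let $\mu,\lambda$ be the meridian and longitude of the $j$th stage knot. The Seifert fibers on the two sides of its boundary torus are $\lambda+\varepsilon p_jq_j\mu$ and $p_{j+1}\lambda+\varepsilon q_{j+1}\mu$, and $\Sigma$ meets that torus in copies of $\lambda$.

Identify $H=H_1(\Sigma;\Q)$ with $\A(K)$, so that $t$ acts as $h$. The annuli are separating, so $h^N$ acts trivially on $H_1(\Sigma;\Z)$. Let $H_e=H_1(F_e;\Q)$, a nondegenerate invariant subspace of $H$. Let $B_e$ be the orthogonal complement in $H_e$ of the subspace for the preceding stage, with $B_e=H_e$ if $j=1$. Then $H$ is the orthogonal sum of the $B_e$. By the cabling formula, the characteristic polynomial of $h$ on $B_e$ is $\Delta_{T(p_j,q_j)}(t^{w_e})$.

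\begin{lemma}\label{aniso}
The space $B_e$ contains no nonzero invariant isotropic subspace, and $H_e$ contains no invariant Lagrangian.
\end{lemma}

\begin{proof}
Cyclotomic polynomials are reciprocal, so the primary components of $h$ are mutually orthogonal and nondegenerate. On $B_e$ the characteristic polynomial is square free. Every invariant subspace is therefore a sum of primary components, which proves the first claim.

Let $d=w_e|n_e|$. The polynomial $\Phi_d$ occurs once on $B_e$. It does not occur at earlier stages, where all eigenvalues have smaller order. So the $\Phi_d$--primary component of $H_e$ is irreducible. An invariant Lagrangian would meet it in a half-dimensional invariant subspace, which is impossible.
\end{proof}

\begin{definition}
For $x\in H$, let $x_e$ be its orthogonal projection to $H_e$. Define
$$s_e(x,x')=\frac{x_e\cdot x'_e}{w_e}.$$
\end{definition}

\section{A signature identity}\label{identity}

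\subsection{Statement of the identity}
Let $W$ be a filling for $K$, and let $Q$ be the kernel of $H\to H_1(\widetilde W;\Q)$. It is an invariant Lagrangian, by Lemmas~\ref{milnor} and~\ref{circle}.

\begin{theorem}\label{id}
Let $x,x'\in Q$, and suppose that $s_e=s_e(x,x')$ is a nonzero integer for every level $e$. Let $S=\prod_e s_e$. Then for every integer $m$,
\begin{equation}\label{eq}
\sum_{e\,:\,w_e\mid m}w_e\Big[\kappa\big(\alpha_e^{m/w_e}y^{S/s_e}\big)-\kappa\big(\beta_e^{m/w_e}y^{S/s_e}\big)\Big]=0
\end{equation}
as a rational function of $y$.
\end{theorem}

Reversing an orientation convention replaces $m$ by $-m$ or $y$ by $y^{-1}$, so the statement does not depend on such conventions.

\subsection{Key steps of the proof}
Since $Q$ is isotropic, the functionals $a\mapsto x\cdot a$ and $a\mapsto x'\cdot a$ vanish on $Q$. They therefore extend to homomorphisms $u,u'\colon H_1(\widetilde W;\Z)\to\Q$. By Lemma~\ref{circle}(1), these take values in $\Z[1/\delta]$ for some $\delta$. Let $\ell$ be any prime with $\ell\equiv1 \pmod N$ that does not divide $\delta S$, and reduce $u$ and $u'$ modulo $\ell$.

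Let $A=H_1(\widetilde W;\F_\ell)$. Choose a power $R$ of $\ell$ with $R\ge\max(\ell,\dim A)$; note that $R\equiv1\pmod N$. Let $U\subset A$ be the kernel of $(t^N-1)^R=t^{NR}-1$. By Fitting's lemma $U$ is a direct summand of the module $A$, and it contains the image of $H_1(\Sigma;\F_\ell)$. The automorphism $\theta=t^R$ of $U$ satisfies $\theta^N=1$. Passing from $t$ to $t^R$ is what allows for Jordan blocks in $A$, over which we have no control.

Define a $\theta$--invariant bilinear form on $U$ by
$$\omega(a,b)=\frac1N\sum_{j=0}^{N-1}u(\theta^ja)\,u'(\theta^jb).$$
Let $G$ be the Heisenberg group $U\times\F_\ell$, with product
$$(a,c)(b,c')=(a+b,\ c+c'+\omega(a,b)).$$
The element $z=(0,1)$ is central, and the commutator of $(a,c)$ and $(b,c')$ is $z^{\omega(a,b)-\omega(b,a)}$. Let $\theta$ act on $G$ by $(a,c)\mapsto(\theta a,c)$.

Take a base point $*\in P$. Let $\mu$ be the meridian that it traces out in the mapping torus, so that $\pi_1(W_R)=\pi_1(\widetilde W)\rtimes\langle\mu^R\rangle$.

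\begin{lemma}\label{rep}
There is a surjection $\rho\colon\pi_1(W_R)\to G\rtimes_\theta\Z$ that takes $\pi_1(\widetilde W)$ onto $G$ and $\mu^R$ to the generator of $\Z$, and that takes each boundary circle of $F_e$ to $z^{s_e}$.
\end{lemma}

Let $\widehat W\to W_R$ be the corresponding regular cover. It is a $G$--cover of $\widetilde W$, with boundary $\widehat\Sigma\times\R$ for a $G$--cover $\widehat\Sigma\to\Sigma$. The generator of $\Z$ acts on the boundary by a translation together with a lift $\hat h$ of $h^R$. This lift fixes a point over $*$ and satisfies $\hat hg\hat h^{-1}=\theta(g)$ for $g\in G$.

Each annulus of $\Sigma$ lifts to a union of annuli that cover it with degree $\ell$, since $z^{s_e}$ has order $\ell$. Delete the interiors of all these annuli from $\widehat\Sigma$ and cap the resulting boundary circles with disks. Call the resulting closed surface $Y$.

\begin{lemma}\label{action}
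The map $\hat h^N$ is the identity outside the lifted annuli. Hence the finite group $G\rtimes_\theta\Z/N$ acts on $Y$, by rotations on the caps. This action preserves a Lagrangian in $H_1(Y;\Q)$.
\end{lemma}

Theorem~\ref{id} will follow by applying Lemma~\ref{gsig} to this action.

\subsection{Proof of Lemma~\ref{rep}}
The projection $\pi_1(\widetilde W)\to A\to U$ extends to a surjection $\pi_1(W_R)\to U\rtimes_\theta\Z$ that takes $\mu^R$ to the generator. The group $G\rtimes_\theta\Z$ is a central extension of $U\rtimes_\theta\Z$ by $\langle z\rangle$. The obstruction to lifting lies in $H^2(\pi_1(W_R);\F_\ell)$, which injects into $H^2(W_R;\F_\ell)=0$. So a lift $\rho$ exists. After multiplying it by a homomorphism $\pi_1(W_R)\to\Z\to\langle z\rangle$, we may assume that $\rho(\mu^R)$ is the generator of $\Z$.

Let $F$ be a component of $F_e$. Its boundary is conjugate to $\prod[a_k,b_k]$, where the $a_k,b_k$ give a symplectic basis of $H_1(F)$. Thus $\rho(\partial F)=z^s$, with
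$$s=\sum_k\big(\omega(a_k,b_k)-\omega(b_k,a_k)\big).$$
If $x_F$ denotes the orthogonal projection of $x$ to $H_1(F;\Q)$, then
$$\sum_k\big((x\cdot a_k)(x'\cdot b_k)-(x\cdot b_k)(x'\cdot a_k)\big)=x_F\cdot x'_F.$$
Apply this to each of the surfaces $h^{Rj}F$ for $0\le j<N$. These run through every component of $F_e$ exactly $N/w_e$ times. Hence, modulo $\ell$,
$$s=\frac1N\sum_{j=0}^{N-1}x_{h^{Rj}F}\cdot x'_{h^{Rj}F}=\frac{x_e\cdot x'_e}{w_e}=s_e.$$
Since $s_e\not\equiv0\pmod\ell$, the image of $\pi_1(\widetilde W)$ contains $z$. It also maps onto $U$, so it is all of $G$.\qed

\subsection{Proof of Lemma~\ref{action}}
The map $\hat h^N$ commutes with $G$ and fixes one point over $*$, so it fixes all of them. It covers the identity of $P$, so it is the identity over $P$.

On each annulus of $\Sigma$, the map $h^N$ fixes the boundary pointwise. Therefore $h^{NR}$ makes a number of full twists that is divisible by $\ell$. The lifted annuli have degree $\ell$, so if $\hat h^N$ is the identity on one end of a lifted annulus, it is the identity on the other. It is then the identity on the whole adjacent piece, being a lift of the identity that has a fixed point. Working outward from $P$ proves the first claim.

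The module $\F_\ell[G]$ has a filtration with trivial quotients, because $G$ is an $\ell$--group. By Lemma~\ref{circle}(2), it follows that $H_*(\widehat W;\F_\ell)$ is finite dimensional. Now $\widehat W$ is an infinite cyclic cover of the compact manifold $\widehat W/\Z$, so its homology is computed by a finite free complex over $\Z[t^{\pm1}]$. This complex is acyclic over $\F_\ell(t)$. Ranks of matrices cannot increase on reduction modulo $\ell$, so it is also acyclic over $\Q(t)$. Thus $H_*(\widehat W;\Q)$ is finite dimensional.

By Lemma~\ref{milnor}, the kernel $\widehat Q$ of $H_1(\widehat\Sigma;\Q)\to H_1(\widehat W;\Q)$ is Lagrangian. It is invariant under $G$ and $\hat h$. The cores of the lifted annuli span an invariant isotropic subspace $I$, and $I^\perp/I$ is equivariantly isometric to $H_1(Y;\Q)$. The image of $\widehat Q\cap I^\perp$ in $I^\perp/I$ is the required Lagrangian.\qed

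\subsection{Proof of Theorem~\ref{id}}
Let $k$ be prime to $\ell$. Set $y=\exp(2\pi\sqrt{-1}\,k/\ell)$ and $\gamma=z^{kS}\hat h^m$. The power $\gamma^N=z^{kSN}$ generates $\langle z\rangle$, which acts freely on $\widehat\Sigma$. So every fixed point of $\gamma$ on $Y$ is the center of a cap.

Consider an annulus of level $e$. It is preserved by $h^{Rm}$ exactly when $w_e$ divides $m$; assume that this holds. Each of its lifts has stabilizer $\langle z\rangle$ in $G$, so the lifts form an affine space over $U$. On this space $\gamma$ acts as $\hat h^m$ does, by an affine map with linear part $\theta^m$ and order dividing $N$. Since $N$ is prime to $\ell$, the barycenter of any orbit is fixed. The number of lifts preserved by $\gamma$ is therefore
$$\nu=|\ker(\theta^m-1)|\ge1.$$
This number does not depend on the annulus or on $e$.

Take one of these $\nu$ lifts. On its inner end, $\hat h^m$ rotates by an $N$th root of unity whose $\ell$th power is $\alpha_e^{Rm/w_e}$. Since $\ell\equiv R\equiv1\pmod N$, that root is $\alpha_e^{m/w_e}$. In the same way, $\hat h^m$ rotates the outer end by $\beta_e^{m/w_e}$. The deck transformation $z^{s_e}$ rotates both ends by $\exp(2\pi\sqrt{-1}/\ell)$, so $z^{kS}$ rotates both by $y^{S/s_e}$.

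The two caps induce opposite orientations on the core of the annulus. Up to a sign that is the same for all annuli, their centers together contribute
$$\kappa\big(\alpha_e^{m/w_e}y^{S/s_e}\big)-\kappa\big(\beta_e^{m/w_e}y^{S/s_e}\big)$$
to the sum in Lemma~\ref{gsig}. There are $w_e$ annuli of level $e$. By Lemmas~\ref{gsig} and~\ref{action}, $\nu$ times the left side of~\eqref{eq} vanishes at $y$.

The left side of~\eqref{eq} does not depend on $\ell$, and by Dirichlet's theorem there are infinitely many choices of $\ell$. It is thus a rational function with infinitely many zeros, so it is zero.\qed

\section{The kernel of a slice disk}\label{sec-disks}

We keep the filling $W$ and the Lagrangian $Q$, and now regard each $s_e$ as a bilinear form on $Q$.

Let $V\subset H$ be a nondegenerate subspace, and let $Q_V$ be the orthogonal projection of $Q$ to $V$. The orthogonal complement of $Q_V$ in $V$ is $Q\cap V$, which is contained in $Q_V$. Hence $\dim Q_V\ge\frac12\dim V$. Equality holds exactly when $Q_V=Q\cap V$, that is, when the projection preserves $Q$. In that case $Q\cap V$ is Lagrangian in $V$, and we say that {\it $Q$ splits along $V$}. In particular:
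\begin{equation}\label{split}
\text{If a nondegenerate alternating form on $V$ vanishes on $Q_V$, then $Q$ splits along $V$.}
\end{equation}

\begin{lemma}\label{linear}
No $s_e$ vanishes identically on $Q$. If $e\ne f$ and $s_e=\pm s_f$ on $Q$, then $e$ and $f$ belong to different summands, the sign is negative, $w_e=w_f$, and $Q$ splits along $H_e\oplus H_f$.
\end{lemma}

\begin{proof}
By Lemma~\ref{aniso}, $Q$ does not split along any $H_e$. The first claim then follows from~\eqref{split}.

Suppose that $s_e=\eta s_f$ on $Q$, with $\eta=\pm1$. If $e$ and $f$ belong to the same summand, we may assume that $H_f\subset H_e$, so that $w_f>w_e$. The form $s_e-\eta s_f$ is the intersection form multiplied by $1/w_e-\eta/w_f$ on $H_f$, and by $1/w_e$ on the orthogonal complement of $H_f$ in $H_e$. It is therefore nondegenerate on $H_e$. By~\eqref{split}, $Q$ splits along $H_e$, a contradiction.

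So the summands are different, and $s_e-\eta s_f$ is nondegenerate on $H_e\oplus H_f$. Thus $Q$ splits along this subspace, which gives $w_es_e+w_fs_f=0$ on $Q$. Since $s_f\ne0$, we conclude that $\eta w_e+w_f=0$.
\end{proof}

Group the levels into classes by the relation $s_e=\pm s_f$ on $Q$. Three nonzero forms cannot be pairwise opposite, so each class has at most two elements. Call a class {\it balanced} if it has two elements $e,f$, with $\alpha_f=\alpha_e^{-1}$ and $\beta_f=\beta_e^{-1}$.

\begin{lemma}\label{balanced}
Every class is balanced.
\end{lemma}

\begin{proof}
Finitely many nonzero polynomials on the rational vector space $Q\times Q$ have a common nonvanishing point. So we can choose $x,x'\in Q$ such that the numbers $s_e=s_e(x,x')$ are nonzero, and $|s_e|=|s_f|$ only when $e$ and $f$ lie in the same class. After scaling $x$, these numbers are integers and Theorem~\ref{id} applies.

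Write $S/s_e=\eta_ed_e$, with $\eta_e=\pm1$ and $d_e>0$. The number $d_e$ depends only on the class of $e$, and it is different for different classes. For $m=w_ev$, the term of~\eqref{eq} indexed by $e$ has the expansion
$$2\eta_ew_e\sum_{a\ge1}\big(\alpha_e^{\eta_eav}-\beta_e^{\eta_eav}\big)\,y^{ad_e}.$$
In a class $\{e,f\}$ we have $w_f=w_e$ and $\eta_f=-\eta_e$. Hence a balanced class contributes zero for every $m$.

If there are unbalanced classes, take the one with the least $d_e$. Consider the coefficient of $y^{d_e}$ in~\eqref{eq}, with $m=\eta_ew_ev$. If the class is $\{e\}$, taking $v=1$ gives $\alpha_e=\beta_e$, which is false. If the class is $\{e,f\}$, we get
$$\alpha_e^v+\beta_f^{-v}=\beta_e^v+\alpha_f^{-v}\qquad\text{for all }v\in\Z.$$
Distinct characters of $\Z$ are linearly independent, so $\{\alpha_e,\beta_f^{-1}\}=\{\beta_e,\alpha_f^{-1}\}$ as multisets. Since $\alpha_e\ne\beta_e$, the class is balanced. This is a contradiction.
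\end{proof}

\begin{proof}[Proof of Theorem~\ref{disks}]
By Lemmas~\ref{linear} and~\ref{balanced}, each level $e$ has a unique partner $e^*$. The partner lies in a different summand, and satisfies $s_{e^*}=-s_e$, $w_{e^*}=w_e$ and $\alpha_{e^*}=\alpha_e^{-1}$. Since $|n_e|\ge6$, the last equation gives $n_{e^*}=-n_e$.

Partners of top levels are top levels. This partitions the summands into pairs $\{i,j\}$, and $Q$ splits along $V=\A(K_i)\oplus\A(K_j)$ for each pair.

Let $e$ be any level of $K_i$. We claim that $e^*$ is a level of $K_j$. Choose $x,x'\in Q$ with $s_e(x,x')\ne0$. Projecting them to $V$ keeps them in $Q$ and does not change $s_e(x,x')$. So $s_{e^*}$ is nonzero on $Q\cap V$, which proves the claim.

The levels of $K_i$ and $K_j$ thus correspond bijectively. The correspondence preserves $w_e$, so it preserves the order of the stages. The projection to $B_e\oplus B_{e^*}$ is the projection to $H_e\oplus H_{e^*}$, minus the corresponding projection for the preceding stage if there is one. Both of these preserve $Q$, so $Q$ splits along $B_e\oplus B_{e^*}$.

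By Lemma~\ref{aniso}, the invariant Lagrangian $Q\cap(B_e\oplus B_{e^*})$ meets each factor trivially. It is therefore the graph of a module isomorphism $B_e\to B_{e^*}$. Summing over the levels of $K_i$ shows that $Q\cap V$ is the graph of an isomorphism $\A(K_i)\to\A(K_j)$.

It remains to compare the knots. Their signs are opposite, because $n_{e^*}=-n_e$. The numbers $w_e$ and $|n_e|$ determine the cabling parameters at every stage after the first. At the first stage, the characteristic polynomial of $B_e$ determines $\Delta_{T(p_1,q_1)}$, and hence the torus knot. Thus $K_j=-K_i$.
\end{proof}

\section{The concordance genus}\label{sec-main}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $K$ is nontrivial. Let $X$ be the exterior of a concordance from $K$ to $J$. We first show that $\A(K)\to H_1(\widetilde X;\Q)$ is injective.

Follow the concordance by its reflection, to obtain a concordance from $K$ to $K$. The exterior $W$ of this concordance contains $X$ and is a filling for $K\cs-K$. Let $Q\subset\A(K)\oplus\A(-K)$ be its kernel. Write $K$ as a sum of algebraic knots and their mirror images. Since the $K_i$ are distinct, no two of these summands are mirror images of each other. Theorem~\ref{disks} must therefore pair each summand of $K$ with a summand of $-K$. So $Q$ is the graph of an isomorphism $\A(K)\to\A(-K)$, and $Q\cap\A(K)=0$. An element of $\A(K)$ that vanishes in $H_1(\widetilde X;\Q)$ also vanishes in $H_1(\widetilde W;\Q)$, so it is zero.

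Now let $Q'$ be the kernel of $\A(K)\oplus\A(-J)\to H_1(\widetilde X;\Q)$. It equals its own annihilator for the rational Blanchfield pairing, which is nonsingular and is the orthogonal sum of the pairings of $K$ and $-J$; see~\cite[Theorem 4.4]{cot}. We have just shown that $Q'\cap\A(K)=0$, so $Q'$ injects into $\A(-J)\cong\A(J)$.

Moreover, $Q'$ projects onto $\A(K)$. Otherwise some nonzero $a\in\A(K)$ would annihilate its projection, and then $(a,0)$ would lie in $Q'$. Thus $\A(K)$ is a quotient of a submodule of $\A(J)$.

It follows that $\Delta_K$ divides $\Delta_J$ over $\Q$, and by Gauss's lemma over $\Z$. Since $K$ is fibered,
$$2g_3(J)\ge\deg\Delta_J\ge\deg\Delta_K=2g_3(K)=2\sum_i|a_i|\,g_3(K_i).$$
Taking $J=K$ realizes this bound in both categories.
\end{proof}

For the example of the introduction, we get $g_c(T(2,105)\cs-T(2,15))=59$. Every concordant knot has $\Phi_{30}^2$ as a factor of its Alexander polynomial, although the signature function has no jump at any root of $\Phi_{30}$.

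\section{Concordances to $L$--space knots}\label{sec-lspace}

The invariant $\tau$ is a homomorphism on the smooth concordance group~\cite{os1}. It equals $g_3$ on strongly quasipositive knots~\cite{liv-tau} and on $L$--space knots~\cite{os2}. Algebraic knots are closures of positive braids, and so are strongly quasipositive.

\begin{proof}[Proof of Theorem~\ref{lspace}]
Suppose that $K$ is smoothly concordant to a knot $J$ with $\tau(J)=g_3(J)$. The Heegaard Floer invariant and Theorem~\ref{main} give, respectively,
$$g_3(J)=\sum_i a_i\,g_3(K_i)\qquad\text{and}\qquad g_3(J)\ge\sum_i|a_i|\,g_3(K_i).$$
Hence every $a_i\ge0$. Conversely, if every $a_i\ge0$ then $K$ is itself the closure of a positive braid. This proves (1).

For (2), let $J$ be an $L$--space knot. As above, every $a_i\ge0$ and $g_3(J)=g_3(K)$. If $J$ is trivial, then so is $K$. Otherwise we finish as in~\cite{liv-L}. Since $\Delta_K$ divides $\Delta_J$ and $\deg\Delta_J\le\deg\Delta_K$, the two polynomials are equal. The Alexander polynomial of a torus knot begins with $1-t$, so
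$$\Delta_J=1-\Big(\sum_i a_i\Big)t+\cdots.$$
By a theorem of Hedden and Watson~\cite{hw}, the Alexander polynomial of a nontrivial $L$--space knot also begins with $1-t$. Thus $\sum a_i=1$.
\end{proof}

\section{Generalizing to other iterated torus knots}\label{limits}

\subsection{What the identity does not see}
The identity~\eqref{eq} records the twisting of $h$ along an annulus only modulo full twists. This suffices for algebraic knots, because $\alpha_e\ne\beta_e$ and $\alpha_e$ determines $n_e$. Both properties can fail for other cables. For instance, the summands of $T(2,3;2,1)\cs-T(2,3;2,-1)$ have mutually inverse rotation numbers at both stages, although they are not mirror images. Our argument does not determine the concordance genus of this knot.

\subsection{Open problem}
Gordon~\cite{gordon} asked whether a knot that is minimal for ribbon concordance lies below every knot in its smooth concordance class. Gilmer~\cite{gilmer} showed that the Alexander polynomial of the lower knot in a ribbon concordance divides that of the upper one. Theorem~\ref{main} establishes this divisibility for linear combinations of algebraic knots, with no ribbon hypothesis. We do not know whether the ribbon concordances themselves exist.

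\end{document}
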